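\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{corollary}{Corollary}

\begin{document}

\title[A Sharp Entropy Threshold for Blow-up]{A Sharp Entropy Threshold for Blow-up\\ in the Semilinear Heat Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal constant in the $\eps$-regularity theorem for classical solutions of $u_t=\Delta u+|u|^{p-1}u$ on $\RR^n$. It is the Giga--Kohn energy of the constant self-similar profile. Below that threshold we prove an explicit pointwise bound that does not depend on $n$. There is no restriction on the exponent $p>1$, the sign of the solution, or the blow-up rate. We also show that the constants are the only nonzero bounded profiles of least energy. The proofs use a monotone deformation of the equation.
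\end{abstract}

\maketitle

This paper concerns the least amount of energy that a solution of
\begin{equation}\label{heat}
  u_t=\Delta u+|u|^{p-1}u, \qquad x\in\RR^n,\quad p>1,
\end{equation}
needs in order to become singular. Put
\[
  \beta=\frac1{p-1},\qquad \kappa=\beta^\beta,\qquad \rho(y)=(4\pi)^{-n/2}e^{-|y|^2/4}.
\]
The energy in question is that of Giga and Kohn \cite{GK1}:
\[
  E(w)=\int\Big(\frac12|\nabla w|^2+\frac\beta2 w^2-\frac{|w|^{p+1}}{p+1}\Big)\rho\,dy .
\]
For $a\in\RR^n$ and $\tau>0$, let $F_{a,\tau}(v)$ be the energy of $y\mapsto\tau^\beta v(a+\sqrt\tau\,y)$. Throughout, initial data are bounded $C^1$ functions with bounded gradient, and solutions are classical and bounded on compact time intervals. If $u$ blows up at time $T$, then $F_{a,T-t}(u(t))$ is nonincreasing in $t$, so we can define the \emph{density}
\[
  \Theta(u,a)=\lim_{t\uparrow T}F_{a,T-t}(u(t)).
\]
We call $a$ a \emph{blow-up point} if $u$ is unbounded in every neighborhood of $(a,T)$. For the solution $\kappa(T-t)^{-\beta}$, every point is a blow-up point of density
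\[
  E_*:=E(\kappa)=\frac{\kappa^2}{2(p+1)}.
\]

The $\eps$-regularity theory for \eqref{heat} says that sufficiently small energy prevents blow-up. See \cite{GK3} for subcritical $p$, and \cite{CDZ}, \cite{So} for supercritical $p$. The smallness required there depends on $n$ and is not explicit. Hence the following question:

\begin{quote}
{\bf Q1}. How small can $\Theta(u,a)$ be at a blow-up point?
\end{quote}

By a \emph{profile} we mean a bounded solution of
\begin{equation}\label{profile}
  \Delta w-\tfrac12\,y\cdot\nabla w-\beta w+|w|^{p-1}w=0
\end{equation}
on $\RR^n$. A nonzero profile gives the solution $(-t)^{-\beta}w(x/\sqrt{-t})$, which blows up at the origin with density $E(w)$. So Q1 is closely tied to:

\begin{quote}
{\bf Q2}. Which nonzero profiles have the least energy?
\end{quote}

When $(n-2)p<n+2$, the answers follow from classification. Every blow-up is then of type~I, meaning that $(T-t)^\beta\|u(t)\|_\infty$ is bounded \cite{GK2}, \cite{GMS}, and the only profiles are $0$ and $\pm\kappa$ \cite{GK1}. For supercritical $p$ there is no such classification, and type~II blow-up can occur \cite{HV}. Matano and Merle \cite{MM} showed that nonconstant positive \emph{radial} profiles have energy greater than $E_*$ (see also \cite[\S2.2]{PQ}). Wang, Wei and Wu \cite{WWW} removed the symmetry and proved that $\kappa$ has the least energy among \emph{positive} profiles. These results leave open both sign-changing profiles and general type~II singularities.

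We answer both questions for all $n$ and $p$. Following \cite{CM} and \cite{WWW}, define the \emph{entropy} of $v$ up to scale $t\in(0,\infty]$ by
\[
  \lambda_t(v)=\sup\{F_{a,\tau}(v): a\in\RR^n,\ 0<\tau\le t,\ \tau<\infty\}.
\]
Our main result is the following estimate.

\begin{theorem}\label{Main}
Let $u$ be a solution of \eqref{heat} on $\RR^n\times[0,t_1]$ with initial data $u_0$. Suppose that $\lambda_{t_1}(u_0)\le\lambda$, where $0<\lambda<E_*$. Then
\begin{equation}\label{bound}
  \|u(t_1)\|_\infty\le
  \kappa\,\Big[\Big(\frac{E_*}{\lambda}\Big)^{(p-1)/2}-1\Big]^{-\beta}\,t_1^{-\beta}.
\end{equation}
\end{theorem}

The right side does not involve $n$. The following consequences are immediate; for the second, let $t_1\to\infty$.

\begin{corollary}
If the solution with data $u_0$ blows up at time $T$, then $\lambda_T(u_0)\ge E_*$. If $v$ is a nonzero bounded solution of $\Delta v+|v|^{p-1}v=0$ on $\RR^n$, then $\lambda_\infty(v)\ge E_*$.
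\end{corollary}

From Theorem~\ref{Main} we deduce the answers to Q1 and Q2.

\begin{theorem}\label{Density}
If $a$ is a blow-up point of a solution $u$ of \eqref{heat}, then $\Theta(u,a)\ge E_*$.
\end{theorem}

\begin{theorem}\label{Profiles}
If $w$ is a nonzero profile, then $E(w)\ge E_*$, with equality only for $w\equiv\pm\kappa$.
\end{theorem}

The solution $\kappa(T-t)^{-\beta}$ shows that $E_*$ cannot be increased in these theorems. Even for time-independent solutions, $E_*$ is the best constant valid in all dimensions. See section~\ref{Examples}.

To prove Theorem~\ref{Main}, we add the term $\delta u_+^p$ to the equation. This raises the solution, lowers the energy, and preserves the scaling. If $u$ is large somewhere, then a small $\delta$ already causes blow-up. We show that for a suitable choice of $\delta$ the resulting singularity has a constant profile, whose energy is known.

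Several ingredients come from earlier work. Bounding a density from below by forcing a singularity of known type in a nearby flow is a technique of Ilmanen and White \cite{IW}; related arguments appear in \cite{CIMW} and \cite{WWW}. The use of $u^p$ as a subsolution of the linearized equation is due to Friedman and McLeod \cite{FM}. That a solution with a stronger reaction term bounds one with a weaker term is familiar from \cite{BC} and \cite{BCMR}. We choose $\delta$ by Struwe's monotonicity trick \cite{St}. For radial solutions, Matano and Merle \cite{MM} showed by other means that most members of an ordered family have constant profiles.

The standard facts that we use are collected in appendix~\ref{appendix} as (A1)--(A3).

\section{The proof of Theorem~\ref{Main}}

For $\delta\ge0$, consider the equation
\begin{equation}\label{deformed}
  u_t=\Delta u+f_\delta(u),\qquad f_\delta(u)=|u|^{p-1}u+\delta u_+^p .
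\end{equation}
Its energy is
\[
  E^\delta(w)=E(w)-\frac{\delta}{p+1}\int w_+^{p+1}\rho\,dy,
\]
and we define $F^\delta_{a,\tau}$ from $E^\delta$ as before. Thus $F^\delta_{a,\tau}\le F_{a,\tau}$. The positive constant profile for \eqref{deformed} is $\kappa_\delta=(1+\delta)^{-\beta}\kappa$, and
\begin{equation}\label{constant}
  E^\delta(\kappa_\delta)=(1+\delta)^{-2\beta}E_* .
\end{equation}

We will recognize constant profiles by means of an identity.

\begin{lemma}\label{test}
Let $b>0$, and let $w$ be a solution of
\[
  \Delta w-\tfrac12\,y\cdot\nabla w-\beta w+b|w|^{p-1}w=0
\]
with $w$ and $\nabla w$ bounded. Define
\[
  Q(\phi)=\int\big(|\nabla\phi|^2+\beta\phi^2-pb|w|^{p-1}\phi^2\big)\rho .
\]
Then $\phi=|w|^p$ satisfies
\[
  Q(\phi)+\int\phi^2\rho=-p(p-1)\int|w|^{2p-2}|\nabla w|^2\rho .
\]
In particular, the left side is negative unless $w$ is constant.
\end{lemma}

\begin{proof}
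Let $I=\int|w|^{2p-2}|\nabla w|^2\rho$. Multiplying the equation by $|w|^{2p-2}w\rho$ and integrating gives
\[
  b\int|w|^{3p-1}\rho=(2p-1)I+\beta\int\phi^2\rho .
\]
Therefore $Q(\phi)=\big(p^2-p(2p-1)\big)I-(p-1)\beta\int\phi^2\rho$, and $(p-1)\beta=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Set $\delta_0=(E_*/\lambda)^{(p-1)/2}-1$. By \eqref{constant},
\begin{equation}\label{above}
  E^\delta(\kappa_\delta)>\lambda\qquad\text{for } 0\le\delta<\delta_0 .
\end{equation}
The hypotheses are unchanged if $u$ is replaced by $-u$, so it is enough to prove that $u(\cdot,t_1)\le\kappa(\delta_0t_1)^{-\beta}$.

Let $u^\delta$ be the maximal solution of \eqref{deformed} with data $u_0$, and let $T(\delta)$ be its existence time. Put
\[
  S(\delta)=\min\{T(\delta),t_1\},\qquad M=\sup_{\RR^n\times[0,t_1]}|u| .
\]
If $0\le\delta\le\delta'$, then by comparison
\begin{equation}\label{order}
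  -M\le u\le u^\delta\le u^{\delta'}
\end{equation}
at all times $t\le t_1$ at which these solutions exist. So $u^\delta$ cannot blow up before time $S(\delta')$. In other words, $S$ is nonincreasing.

\begin{claim}\label{separation}
If $0\le\delta<\delta'$ and $0<t<S(\delta')$, then at time $t$
\begin{align}
  u^{\delta'}-u^\delta&\ge(\delta'-\delta)\,t\,(u^\delta)_+^p, \label{sep1}\\
  u^\delta&\le\kappa\big((\delta'-\delta)t\big)^{-\beta}. \label{sep2}
\end{align}
\end{claim}

Let $\sigma\in[\delta,\delta']$ and $L=\partial_t-\Delta-f_\sigma'(u^\sigma)$. Let $g(r)=r_+^p$ and $z=g(u^\sigma)$. By (A1), the derivative $\psi=\partial_\sigma u^\sigma$ satisfies
\[
  L\psi=z,\qquad \psi(\cdot,0)=0 .
\]
The function $g$ is convex and $C^1$, and $g'f_\sigma=f_\sigma'g$. Hence $Lz\le0$ in the sense of distributions, and so $L(tz)\le z$. The maximum principle gives $\psi\ge tz$.

Thus for fixed $(x,t)$, the function $Y(\sigma)=u^\sigma(x,t)$ satisfies $Y'\ge tY_+^p$ on $[\delta,\delta']$. This gives \eqref{sep1}. If $Y(\delta)>0$, it also gives
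\[
  Y(\delta)^{1-p}\ge Y(\delta)^{1-p}-Y(\delta')^{1-p}\ge(p-1)(\delta'-\delta)t,
\]
which is \eqref{sep2}. If $Y(\delta)\le 0$, then \eqref{sep2} is trivial. Claim~\ref{separation} is proved.

If $S(\delta')=t_1$ for every $\delta'<\delta_0$, the theorem follows from \eqref{sep2} by taking $\delta=0$ and letting $\delta'\uparrow\delta_0$ and $t\uparrow t_1$. So we assume that $S(\delta_1)<t_1$ for some $\delta_1<\delta_0$, and we seek a contradiction.

On $(\delta_1,\delta_0)$ we have $T=S<t_1$. A monotone function is differentiable almost everywhere, so we may fix a point $\delta\in(\delta_1,\delta_0)$ at which $S$ is differentiable. Write $v=u^\delta$ and $T_*=T(\delta)$. There is a $K>0$ such that
\begin{equation}\label{lipschitz}
  S(\delta+h)\ge T_*-Kh\qquad\text{for all small } h\ge0 .
\end{equation}

\begin{claim}\label{rate}
There is a constant $C$ such that for all small $\tau>0$,
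\begin{equation}\label{upper}
  -M\le u^{\delta+h}(\cdot,T_*-\tau)\le C\tau^{-\beta}
  \qquad\text{whenever } 0\le h\le\frac{\tau}{4K}.
\end{equation}
Also, $\sup v(\cdot,T_*-\tau)\ge\kappa_\delta\tau^{-\beta}$.
\end{claim}

Let $\delta'=\delta+\tau/(2K)$. By \eqref{lipschitz}, $S(\delta')>T_*-\tau$. Since $\delta'-(\delta+h)\ge\tau/(4K)$, the upper bound in \eqref{upper} follows from \eqref{sep2}, with $C=\kappa(8K/T_*)^\beta$ if $\tau\le T_*/2$. The lower bound is \eqref{order}. If the last assertion failed, then from time $T_*-\tau$ on, $v$ would lie below a spatially constant solution that stays bounded up to time $T_*$. As $v\ge-M$, it could not blow up at $T_*$. This proves claim~\ref{rate}.

We say that $U$ is a \emph{limit solution} if there are $x_j\in\RR^n$ and $\tau_j\downarrow0$ such that
\begin{equation}\label{rescale}
  U_j(x,t)=\tau_j^\beta\,v(x_j+\sqrt{\tau_j}\,x,\ T_*+\tau_jt)
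\end{equation}
converges to $U$ locally uniformly on $\RR^n\times(-\infty,0)$. By claim~\ref{rate} and (A2), every sequence \eqref{rescale} has a subsequence converging in $C^{2,1}_{\rm loc}$. Each limit solution solves \eqref{deformed} and satisfies
\[
  0\le U\le C(-t)^{-\beta},\qquad |\nabla U|\le C'(-t)^{-\beta-1/2}.
\]
For fixed $t$, the functions $U_j$ and $\nabla U_j$ are bounded on $\RR^n$ uniformly for large $j$, so the energies converge. By the monotonicity formula (A3), for every $\tau>0$,
\begin{equation}\label{limitenergy}
  F^\delta_{0,\tau}(U(-\tau))
  \le\limsup_{j}F^\delta_{x_j,T_*}(u_0)
  \le\lambda_{t_1}(u_0)\le\lambda .
\end{equation}
The set of limit solutions is invariant under parabolic scaling. By a diagonal argument, it is also closed under locally uniform convergence.

\begin{claim}\label{selfsimilar}
Some limit solution has the form $U=(-t)^{-\beta}w(x/\sqrt{-t})$ with $w>0$.
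\end{claim}

By the last assertion of claim~\ref{rate}, the points $x_j$ can be chosen so that the limit is positive at $(0,-1)$. Let $W(y,s)$ be this limit in the similarity variables centered at $(0,0)$, as in (A3). The function $e(s)=E^\delta(W(\cdot,s))$ is bounded and nonincreasing on $\RR$, so $\iint W_s^2\rho<\infty$. Hence translates of $W$ in $s$ converge, along sequences tending to $+\infty$ and $-\infty$, to solutions $w^+$ and $w^-$ that do not depend on $s$. Testing their equation with $w^\pm\rho$ gives
\[
  e(\pm\infty)=E^\delta(w^\pm)
  =\Big(\frac12-\frac1{p+1}\Big)(1+\delta)\int(w^\pm)^{p+1}\rho\ \ge0 .
\]
If $w^-\equiv0$, then $e$ is constant, so $W_s\equiv0$ and $W\equiv w^-\equiv0$, which is false. Therefore $w:=w^-$ is nonzero, and it is positive by the strong maximum principle. The corresponding self-similar solution is a limit of rescaled limit solutions. This proves claim~\ref{selfsimilar}.

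\begin{claim}\label{isconstant}
The function $w$ in claim~\ref{selfsimilar} is constant.
\end{claim}

Let $x_j$ and $\tau_j$ be sequences that produce $U$. Put $h_j=\tau_j/K$, and let $\tilde U_j$ be defined by \eqref{rescale} with $u^{\delta+h_j}$ in place of $v$. If $t\le-4$, then $h_j\le\tau_j|t|/(4K)$, so \eqref{upper} applies. After passing to a subsequence, $\tilde U_j$ converges on $\RR^n\times(-\infty,-4)$ to a solution $\tilde U$ of \eqref{deformed}, with the same $\delta$ because $h_j\to0$.

Since $p\beta=\beta+1$, the inequality \eqref{sep1} rescales to
\[
  \tilde U_j-U_j\ge K^{-1}(T_*+\tau_jt)\,(U_j)_+^p .
\]
Thus $V=\tilde U-U$ satisfies $V\ge cU^p>0$, where $c=T_*/K$. Because $f_\delta$ is convex on $[0,\infty)$, we also have $V_t-\Delta V\ge f_\delta'(U)V$. Write
\[
  V(x,t)=(-t)^{-\beta-1}Z(y,s),\qquad y=x/\sqrt{-t},\quad s=-\log(-t).
\]
Then for $s<-\log4$,
\begin{equation}\label{Z}
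  Z_s\ge\Delta Z-\tfrac12\,y\cdot\nabla Z+\big(f_\delta'(w)-\beta-1\big)Z,
  \qquad Z\ge cw^p .
\end{equation}

Let $Q$ be the form of lemma~\ref{test} with $b=1+\delta$, and let $\phi\in C^1_c(\RR^n)$. As in \cite{FS}, we multiply \eqref{Z} by $\phi^2\rho/Z$ and integrate:
\begin{align*}
  \frac d{ds}\int\phi^2(\log Z)\,\rho
  &\ge\int\Big(\phi^2|\nabla\log Z|^2-2\phi\nabla\phi\cdot\nabla\log Z\Big)\rho\\
  &\qquad+\int\big(f_\delta'(w)-\beta-1\big)\phi^2\rho\\
  &\ge-Q(\phi)-\int\phi^2\rho .
\end{align*}
The last expression does not depend on $s$. If it were positive, $\int\phi^2(\log Z)\rho$ would tend to $-\infty$ as $s\to-\infty$, contrary to $Z\ge cw^p$. Hence $Q(\phi)+\int\phi^2\rho\ge0$ for all $\phi\in C_c^1$. Using cutoff functions, we obtain the same inequality for $\phi=w^p$. Claim~\ref{isconstant} now follows from lemma~\ref{test}.

Since $w$ is a positive constant, $w\equiv\kappa_\delta$. By \eqref{limitenergy}, $E^\delta(\kappa_\delta)\le\lambda$. This contradicts \eqref{above}.
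\end{proof}

\section{Bounding the Density at a Blow-up Point}

Theorem~\ref{Main} requires an energy bound at every center, whereas Theorem~\ref{Density} concerns a single point. We pass from one to the other by a point-selection argument of the kind used in \cite{PQS}. The energy has a negative term, so we must control its tails. We do this with an estimate of Giga and Kohn \cite{GK2}, whose short proof we include.

\begin{lemma}\label{morrey}
Let $u$ solve \eqref{heat} on $\RR^n\times[0,T)$, with $T<\infty$. There is a constant $C$ such that
\[
  \int_{t_0-2\tau}^{t_0-\tau}\int_{|x-z|<\sqrt\tau}|u|^{p+1}\,dx\,dt\le C\tau^{\,n/2-2\beta}
\]
whenever $z\in\RR^n$ and $0<2\tau\le t_0\le T$.
\end{lemma}

\begin{proof}
Let $w$ be the solution in similarity variables centered at $(z,t_0)$. It exists for all $s\ge-\log t_0$, and $E(w)\le\Lambda:=\lambda_T(u_0)<\infty$. The function $m(s)=\int w^2\rho$ satisfies
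\begin{equation}\label{mass}
  \tfrac12m'=-2E(w)+\frac{p-1}{p+1}\int|w|^{p+1}\rho
  \ \ge\ -2\Lambda+\frac{p-1}{p+1}\,m^{(p+1)/2}.
\end{equation}
If the right side were ever positive, $m$ would become infinite at a finite value of $s$. So $m\le C(p,\Lambda)$. Integrating the equality in \eqref{mass} over an interval of length $\log2$ now bounds $\iint|w|^{p+1}\rho$ on that interval. The lemma follows on returning to the original variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Density}]
Suppose that $a$ is a blow-up point and that $\Theta(u,a)<\lambda<E_*$, with $\lambda>0$. Choose $t'<T$ with $F_{a,T-t'}(u(t'))<\lambda$. By continuity in the center and by (A3), there is an $r>0$ with $r^2<T-t'$ such that
\begin{equation}\label{nearby}
  F_{z,t_0-t}(u(t))\le\lambda
  \qquad\text{if } |z-a|\le r,\quad T-r^2\le t_0\le T,\quad t'\le t<t_0 .
\end{equation}

Let $d(x,t)=\min\{r-|x-a|,\ (t-T+r^2)^{1/2}\}$ and let $T_j\uparrow T$. Choose $(x_j,t_j)$ to maximize $d^{2\beta}|u|$ over $\{|x-a|\le r\}\times[T-r^2,T_j]$. Put $d_j=d(x_j,t_j)$, and define $r_j$ by $r_j^{2\beta}|u(x_j,t_j)|=1$. The maxima tend to infinity, so $d_j/r_j\to\infty$ and $r_j\to0$. If $|x-x_j|\le d_j/2$ and $t_j-d_j^2/2\le t\le t_j$, then $d(x,t)\ge d_j/2$, and hence $|u(x,t)|\le(2/r_j)^{2\beta}$. By (A2), a subsequence of
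\[
  u_j(x,t)=r_j^{2\beta}u(x_j+r_jx,\ t_j+r_j^2t)
\]
converges in $C^{2,1}_{\rm loc}$ to a bounded solution $U$ on $\RR^n\times(-\infty,0]$ with $|U(0,0)|=1$.

Fix $z\in\RR^n$, $t_0\le0$ and $\tau>0$. By \eqref{nearby}, for large $j$,
\begin{equation}\label{average}
  \frac1\tau\int_\tau^{2\tau}F_{z,\sigma}(u_j(t_0-\sigma))\,d\sigma\le\lambda .
\end{equation}
The estimate of lemma~\ref{morrey} is scale invariant. It therefore bounds the integral of $|u_j|^{p+1}$ over $B\times[t_0-2\tau,t_0-\tau]$, uniformly in $j$ and in the ball $B$ of radius $\sqrt\tau$. Since the weight is Gaussian, the region $|x|>R$ makes a contribution to the negative term of \eqref{average} that tends to $0$ as $R\to\infty$, uniformly in $j$. So the negative term converges to the corresponding term for $U$. By Fatou's lemma for the other two terms, \eqref{average} holds for $U$. By (A3) the integrand for $U$ is nondecreasing in $\sigma$, and so $F_{z,\tau}(U(t_0-\tau))\le\lambda$.

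It follows that $\lambda_\ell(U(-\ell))\le\lambda$ for every $\ell>0$. Theorem~\ref{Main} gives $1=|U(0,0)|\le C(p,\lambda)\,\ell^{-\beta}$, which is false for large $\ell$.
\end{proof}

\section{Profiles of Least Energy}

To obtain the strict inequality in Theorem~\ref{Profiles}, we lower the entropy of a nonconstant profile without destroying the blow-up. The perturbation is that of Colding and Minicozzi \cite{CM}, which was adapted to \eqref{heat} in \cite{WWW}. Because of Theorem~\ref{Main}, we need no information about the singularity of the perturbed solution.

\begin{proof}[Proof of Theorem~\ref{Profiles}]
The nonzero constant profiles are $\pm\kappa$, so we must show that $E(w)>E_*$ if $w$ is nonconstant. A profile that is invariant in some direction is a profile in fewer variables, with the same energy. We may therefore assume that $\partial_1w,\dots,\partial_nw$ are linearly independent. We may also assume that $w$ is positive somewhere. Let
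\[
  u(x,t)=(-t)^{-\beta}w(x/\sqrt{-t}),\qquad D=\beta w+\tfrac12\,y\cdot\nabla w .
\]
By (A2) applied to $u$, the first and second derivatives of $w$ are bounded. Also $D\not\equiv0$, since a bounded function that is homogeneous of negative degree vanishes.

For $a\in\RR^n$ and $-1<t_0\le0$, put $H(a,t_0)=F_{a,1+t_0}(w)$.

\begin{claim}\label{strict}
For $0<r<1$, the supremum of $H$ over $\{|a|^2+|t_0|\ge r^2\}$ is less than $E(w)$.
\end{claim}

By scaling, $F_{a,t_0+R^2}(u(-R^2))=H(a/R,t_0/R^2)$. By (A3), this quantity is nondecreasing in $R\ge1$, and it tends to $H(0,0)=E(w)$. Thus $H\le E(w)$, and the supremum in the claim is attained on the compact set where $|a|^2+|t_0|=r^2$.

Suppose that $H(a,t_0)=E(w)$. Then equality holds in (A3), so for $t<-1$,
\[
  \beta u+\tfrac12(x-a)\cdot\nabla u+(t-t_0)u_t=0 .
\]
The same identity holds with $(0,0)$ in place of $(a,t_0)$. Subtracting, we find that
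\[
  \tfrac12\sqrt{-t}\;a\cdot\nabla w(y)+t_0D(y)=0
\]
for all $y$ and all $t<-1$. Hence $a\cdot\nabla w\equiv0$ and $t_0D\equiv0$, so $(a,t_0)=(0,0)$. This proves claim~\ref{strict}.

Let $Q$ be the form of lemma~\ref{test} with $b=1$. The weighted space $H^1_\rho$ embeds compactly in $L^2_\rho$, so $Q$ has a lowest eigenvalue, with an eigenfunction $\phi_1\ge0$. By lemma~\ref{test}, that eigenvalue is less than $-1$. Differentiating \eqref{heat} in $x_i$ and in $t$ shows that $\partial_iw$ and $D$ are eigenfunctions with eigenvalues $-\frac12$ and $-1$. So the quadratic form
\[
  (\eps,a,t_0)\mapsto Q(\eps\phi+a\cdot\nabla w+t_0D)
\]
on $\RR^{n+2}$ is negative definite when $\phi=\phi_1$. It remains so for some nonnegative $\phi\in C_c^\infty$ close to $\phi_1$ in $H^1_\rho$. Fix such a $\phi$, and let $w_\eps=w+\eps\phi$.

The functional $E$ is $C^2$ on $H^1_\rho\cap L^{p+1}_\rho$, and $w$ is a critical point with Hessian $Q$. In that space,
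\[
  (1+t_0)^\beta w_\eps(a+\sqrt{1+t_0}\,y)
  =w+\eps\phi+a\cdot\nabla w+t_0D+o(|\eps|+|a|+|t_0|).
\]
Hence there are $c>0$ and $r\in(0,1)$ such that
\[
  F_{a,1+t_0}(w_\eps)\le E(w)-c\eps^2
  \qquad\text{if } |a|^2+|t_0|\le r^2\text{ and } |\eps|\le r .
\]
For the remaining centers we use claim~\ref{strict}, together with the bound
\[
  |F_{a,\tau}(w_\eps)-F_{a,\tau}(w)|\le C|\eps|,
\]
which is uniform in $a\in\RR^n$ and $\tau\le1$. We conclude that $\lambda_1(w_\eps)<E(w)$ for small $\eps>0$.

By comparison, the solution with data $w_\eps$ lies above $u(\cdot,t-1)$ for as long as both exist. The supremum of the latter tends to $+\infty$ as $t\uparrow1$, so the former blows up at some time $T\le1$. By the corollary to Theorem~\ref{Main},
\[
  E_*\le\lambda_T(w_\eps)\le\lambda_1(w_\eps)<E(w). \qedhere
\]
\end{proof}

\section{Examples}\label{Examples}

For constant data $u_0\equiv c\in(0,\kappa)$, we have $\lambda_1(u_0)=E(c)<E_*$ and
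\[
  u(1)=\kappa\big[(\kappa/c)^{p-1}-1\big]^{-\beta}.
\]
As $c\uparrow\kappa$, the entropy tends to $E_*$ and $u(1)\to\infty$. So no estimate like \eqref{bound} holds for $\lambda=E_*$. As $c\downarrow0$, the right side of \eqref{bound} with $\lambda=E(c)$, divided by $u(1)$, tends to $\sqrt{(p+1)/(p-1)}$. For small entropy, then, the estimate is within that factor of being optimal.

Now let $(n-2)p>n+2$, or equivalently $n>4\beta+2$. The equation $\Delta v+v^p=0$ has a bounded positive radial solution $v_n$ on $\RR^n$ with
\[
  |x|^{2\beta}v_n(x)\to A:=\big(2\beta(n-2-2\beta)\big)^\beta\qquad\text{as } |x|\to\infty
\]
(see \cite[\S9]{QS}). These solutions show that the bound $\lambda_\infty(v)\ge E_*$ of the corollary is asymptotically attained.

\begin{theorem}\label{Limit}
For fixed $p>1$, we have $\lambda_\infty(v_n)\to E_*$ as $n\to\infty$.
\end{theorem}

\begin{proof}
We have $v_n\le C|x|^{-2\beta}$, and so $|\nabla v_n|\le C|x|^{-2\beta-1}$ by (A2). Since $n>4\beta+2$, dominated convergence shows that for each $a$,
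\[
  F_{a,\tau}(v_n)\to E(w_\infty)\quad\text{as }\tau\to\infty,
  \qquad\text{where } w_\infty=A|y|^{-2\beta}.
\]
By (A3), $F_{a,\tau}(v_n)$ is nondecreasing in $\tau$. Hence $\lambda_\infty(v_n)=E(w_\infty)$.

The function $w_\infty$ is a weak solution of \eqref{profile} in $H^1_\rho\cap L_\rho^{p+1}$, so its energy is $(\frac12-\frac1{p+1})\int w_\infty^{p+1}\rho$. Put $q=\beta(p+1)=2\beta+1$. Then $\kappa^{p+1}=\beta^q$ and $\int|y|^{-2q}\rho=4^{-q}\,\Gamma(\frac n2-q)/\Gamma(\frac n2)$. Therefore
\begin{equation}\label{ratio}
  \frac{\lambda_\infty(v_n)}{E_*}
  =\Big(\frac n2-1-\beta\Big)^{q}\,\frac{\Gamma(\frac n2-q)}{\Gamma(\frac n2)},
\end{equation}
which tends to $1$ by Stirling's formula.
\end{proof}

The convergence is fast. For $p=3$, the ratio \eqref{ratio} equals $1+\frac1{(n-2)(n-4)}$, so the lower bound is accurate to about one percent when $n=13$.

\section{Open Problems}

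\begin{enumerate}
\item Our results concern classical solutions up to the first singular time. Does the bound $E_*$ hold at the singular points of every weak solution that satisfies the monotonicity formula? The proof above does not apply to an unstable singular steady state, since the deformed solutions need not stay above it.
\item If $\Theta(u,a)=E_*$, must the blow-up at $a$ be of type~I with profile $\pm\kappa$?
\item For fixed $n$ and supercritical $p$, does $v_n$ have the least entropy among nonzero bounded steady states?
\item Among data with a given value of $\lambda_1(u_0)<E_*$, do constants maximize $\|u(1)\|_\infty$?
\end{enumerate}

\appendix
\section{The semilinear heat equation}\label{appendix}

We record the standard facts about \eqref{deformed} that were used above. For (A1) and (A2), see \cite{QS}; they require only that $f_\delta$ be $C^1$.

\begin{enumerate}[\upshape({A}1)]
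\item For data $u_0$ as in the introduction, there is a unique maximal classical solution on $\RR^n\times[0,T)$ such that $u$ and $\nabla u$ are bounded and continuous on $\RR^n\times[0,t]$ for each $t<T$. If $T<\infty$, then $\|u(t)\|_\infty\to\infty$. Bounded subsolutions and supersolutions obey the comparison principle. The same is true for linear equations with bounded potential. On compact time intervals of existence, the solution is a $C^1$ function of $\delta$ with values in the bounded continuous functions, and its derivative solves the linearized problem.

\item If a solution satisfies $|u|\le N$ on $B_1\times(-1,0]$, then its $C^{2+\alpha,1+\alpha/2}$ norm on $B_{1/2}\times(-\frac14,0]$ is bounded in terms of $n$, $p$, $N$, $\alpha\in(0,1)$ and an upper bound for $\delta$. The equation is invariant under $u\mapsto r^{2\beta}u(rx,r^2t)$, so there is a corresponding estimate at every scale.

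\item (Giga and Kohn \cite{GK1}.) The \emph{similarity variables} centered at $(a,t_0)$ are given by
\[
  w(y,s)=\tau^\beta u(a+\sqrt\tau\,y,\ t_0-\tau),\qquad \tau=e^{-s}.
\]
Since $f_\delta$ is positively homogeneous of degree $p$,
\[
  w_s=\Delta w-\tfrac12\,y\cdot\nabla w-\beta w+f_\delta(w).
\]
Multiplying by $w_s\rho$ and integrating gives
\[
  \frac d{ds}E^\delta(w)=-\int w_s^2\,\rho .
\]
Thus $F^\delta_{a,t_0-t}(u(t))$ is nonincreasing for $t<\min\{t_0,T\}$.
\end{enumerate}

\begin{thebibliography}{BCMR}

\bibitem[BC]{BC} P. Baras and L. Cohen, \emph{Complete blow-up after $T_{\max}$ for the solution of a semilinear heat equation}, J. Funct. Anal. \textbf{71} (1987).

\bibitem[BCMR]{BCMR} H. Brezis, T. Cazenave, Y. Martel and A. Ramiandrisoa, \emph{Blow up for $u_t-\Delta u=g(u)$ revisited}, Adv. Differential Equations \textbf{1} (1996).

\bibitem[CDZ]{CDZ} K.-S. Chou, S.-Z. Du and G.-F. Zheng, \emph{On partial regularity of the borderline solution of semilinear parabolic problems}, Calc. Var. Partial Differential Equations \textbf{30} (2007).

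\bibitem[CIMW]{CIMW} T. H. Colding, T. Ilmanen, W. P. Minicozzi II and B. White, \emph{The round sphere minimizes entropy among closed self-shrinkers}, J. Differential Geom. \textbf{95} (2013).

\bibitem[CM]{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. \textbf{175} (2012).

\bibitem[FS]{FS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980).

\bibitem[FM]{FM} A. Friedman and B. McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J. \textbf{34} (1985).

\bibitem[GK1]{GK1} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. \textbf{38} (1985).

\bibitem[GK2]{GK2} Y. Giga and R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. \textbf{36} (1987).

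\bibitem[GK3]{GK3} Y. Giga and R. V. Kohn, \emph{Nondegeneracy of blowup for semilinear heat equations}, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem[GMS]{GMS} Y. Giga, S. Matsui and S. Sasayama, \emph{Blow up rate for semilinear heat equations with subcritical nonlinearity}, Indiana Univ. Math. J. \textbf{53} (2004).

\bibitem[HV]{HV} M. A. Herrero and J. J. L. Vel\'azquez, \emph{Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{319} (1994).

\bibitem[IW]{IW} T. Ilmanen and B. White, \emph{Sharp lower bounds on density for area-minimizing cones}, Camb. J. Math. \textbf{3} (2015).

\bibitem[MM]{MM} H. Matano and F. Merle, \emph{Threshold and generic type I behaviors for a supercritical nonlinear heat equation}, J. Funct. Anal. \textbf{261} (2011).

\bibitem[PQ]{PQ} P. Pol\'a\v{c}ik and P. Quittner, \emph{Entire and ancient solutions of a supercritical semilinear heat equation}, arXiv:1907.07873.

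\bibitem[PQS]{PQS} P. Pol\'a\v{c}ik, P. Quittner and P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations}, Indiana Univ. Math. J. \textbf{56} (2007).

\bibitem[QS]{QS} P. Quittner and P. Souplet, \emph{Superlinear Parabolic Problems}, 2nd ed., Birkh\"auser, 2019.

\bibitem[So]{So} P. Souplet, \emph{Morrey spaces and classification of global solutions for a supercritical semilinear heat equation in $\RR^n$}, J. Funct. Anal. \textbf{272} (2017).

\bibitem[St]{St} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. \textbf{160} (1988).

\bibitem[WWW]{WWW} K. Wang, J. Wei and K. Wu, \emph{F-stability, entropy and energy gap for supercritical Fujita equation}, arXiv:2407.20035.

\end{thebibliography}

\end{document}
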